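\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Phase transition for long hard rods]{Phase transition and slow entropy decay for long hard rods via the Onsager functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gas of identical, freely rotating hard rods in $\R^3$ has a first order phase transition at every sufficiently large aspect ratio, as predicted by Onsager in 1949. At the transition an isotropic Gibbs measure coexists with a denser one, in which the rods are locally aligned. As a consequence, the volume-independent entropy decay of the Glauber dynamics, which holds at low activity, breaks down: near the transition the decay rate on a torus of side $L$ drops below $e^{-cL^2}$.
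\end{abstract}

\maketitle

\section{Introduction}

The Bakry--\'Emery method, in its version for non-local generators, is an effective tool for showing that a gas relaxes at a rate independent of the volume. Dai Pra and Posta \cite{DP} used it to prove exponential decay of the entropy for the Glauber dynamics of repulsive particles, provided the activity times the excluded volume is less than one. For the spectral gap a wider range of activities was obtained in \cite{KKO}. That range was shown in \cite{GJM} to be free of phase transitions, and for some repulsive potentials it contains all activities. Whether a given gas really needs a restriction on the activity is therefore tied to the existence of a phase transition. The last example of \cite{DP} makes this comparison for long hard rods on $\mathbb Z^2$, where a transition was proved by Disertori and Giuliani \cite{DG}.

Lattice rods are a simplification of the model of Onsager \cite{On}: identical thin rods in $\R^3$, free to translate and rotate, with no interaction except that they cannot overlap. Truncating the virial series at second order, Onsager predicted that the density jumps as the gas passes from an isotropic to a nematic phase. This is the basis of the theory of lyotropic liquid crystals \cite{VL}, but it has remained unproved. Rigorous results on ordering of hard anisotropic particles allow finitely many orientations \cite{BKL,IVZ,DG,DGJ}. First order transitions with a continuous symmetry have been obtained for reflection positive lattice models \cite{BC}, and the virial expansion behind Onsager's functional has been justified at low density \cite{JKT}. Other known transitions in the continuum rely on two species \cite{Ru2}, many-body forces \cite{LMP,DR}, a fixed partition of space \cite{HJLP}, specially built attractive tails of infinite range \cite{OA}, or hyperbolic geometry \cite{BMP}.

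In this paper we prove the transition for Onsager's model itself (Theorem \ref{th:main}). For every large enough, but finite, aspect ratio the pressure is not differentiable at some activity, and two translation invariant Gibbs measures with different densities coexist there. The critical activity and the local distribution of directions in the two phases are asymptotically those given by Onsager's functional. We know of no earlier proof of a phase transition for identical, freely rotating convex hard bodies in Euclidean space. We also show that intermediate densities have a probability exponentially small in the surface, so that the entropy decay rate collapses. Thus, for these rods, the condition of \cite{DP} has the correct order in the aspect ratio.

The dense phase has a continuum of ground states, and no cluster expansion, correlation inequality or reflection positivity is available for it. We use contours as in Pirogov--Sinai theory \cite{Za}, but we never expand either phase. The partition function of a droplet is bounded by completing the droplet with a piece of an equilibrium configuration. The entropy of that piece is controlled, up to a small surface error, by a refinement of Shearer's inequality \cite{CGFS}. A counting lemma then takes the place of the usual induction on the size of contours.

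Two limitations should be stated. The alignment we obtain in the dense phase is local: we do not prove that rotation invariance is broken at infinite distance. Moreover, our use of compactness gives no explicit bound on the aspect ratio.

Section 2 contains the entropy inequality and the counting lemma, neither of which is specific to rods. In Section 3 we state and prove the main theorem. The minimizers of Onsager's functional are studied in the Appendix.

\section{Generalities}

\subsection{Hardcore gases and entropy decay}

Let $(\X,dx)$ be a standard Borel space with a finite nonatomic measure, and let $h:\X^2\to\{0,1\}$ be symmetric and measurable. We say that $x$ and $y$ \emph{overlap} if $h(x,y)=1$. For a finite set $\eta\subset\X$, let $I(\eta)$ be the indicator that no two of its points overlap. Given an activity $z>0$, define
\[
\int f\,d\nu:=\sum_{n\ge0}\frac{z^n}{n!}\int_{\X^n}f(\{x_1,\dots,x_n\})\,dx,\qquad Z:=\int I\,d\nu,\qquad d\mu:=\frac{I\,d\nu}{Z}.
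\]
In the Glauber dynamics each particle dies at rate $1$, and particles are born at rate $z\,dx$ wherever they create no overlap. The dynamics is reversible for $\mu$, with Dirichlet form
\[
\cE(f,g)=\mu\Big[\sum_{x\in\eta}\big(f(\eta\setminus x)-f(\eta)\big)\big(g(\eta\setminus x)-g(\eta)\big)\Big].
\]
The entropy decay rate $\alpha$ and the spectral gap $\gamma$ are the best constants in
\[
\alpha\,{\rm Ent}_\mu(f)\le\cE(f,\log f),\qquad \gamma\,{\rm Var}_\mu(f)\le\cE(f,f).
\]
One always has $\alpha\le2\gamma$. For comparison, the argument of \cite[Section 3.1]{DP} gives
\begin{equation}\label{dp}
\alpha\ge1-z\sup_x\int h(x,y)\,dy .
\end{equation}

\subsection{Entropy and stochastic intensities}

We write $z=\zeta N$, where $N$ will be a large parameter, and set
\[
\phi(\lambda):=\lambda\big(\log(\lambda/\zeta)-1\big),\qquad T_Ng(x):=N\int h(x,y)g(y)\,dy .
\]
Give each particle an arrival time in $[0,1]$; under $\nu$ these times are independent and uniform. Let $\eta_t$ be the set of particles that have arrived by time $t$. We say that a process $\eta$ has \emph{intensity} $\lambda$ if its compensator is $N\lambda_t(x)\,dx\,dt$, and we put $m_t:=\int_0^t\lambda_{t'}\,dt'$. All our intensities are bounded, and the filtration is that of the process unless we say otherwise.

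We use two standard facts \cite{Br}. First, passing to a smaller filtration replaces $\lambda_t$ by its conditional expectation. Second, the law of $\eta$ has density $\prod_{(x,t)\in\eta}(\lambda_t(x)/\zeta)\,\exp(-N\int m_1)$ with respect to $\nu$. Hence its entropy, defined as $-1/N$ times the expected logarithm of this density, is
\begin{equation}\label{ent}
S(\eta)=-E\int_0^1\!\!\int\phi(\lambda_t)\,dx\,dt .
\end{equation}
By Jensen's inequality, for $f\ge0$,
\begin{equation}\label{gibbs}
\frac1N\log\int f\,d\nu\ \ge\ S(\eta)+\frac1N E\log f(\eta),
\end{equation}
with equality when the law of $\eta$ is proportional to $f\,d\nu$. This is a form of the variational representation in \cite{BDM}.

Suppose that $f$ does not depend on the arrival times and that
\begin{equation}\label{stable}
f(\eta\cup x)\le e\,f(\eta)\,I(\eta\cup x).
\end{equation}
The law proportional to $f\,d\nu$ has intensity $\zeta\Phi_t(\eta_{t-}\cup x)/\Phi_t(\eta_{t-})$, where $\Phi_t(\eta)$ is the $\nu$-integral of $f(\eta\cup\cdot)$ over the particles arriving after $t$. This intensity is at most $e\zeta$, and it vanishes if $x$ overlaps $\eta_{t-}$.

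For a process with intensity $\lambda$, in any filtration, define
\begin{equation}\label{mart}
Y_t(x):=e^{T_Nm_t(x)}\prod_{y\in\eta_t}\big(1-h(x,y)\big).
\end{equation}
It solves $dY_t(x)=-Y_{t-}(x)\int h(x,y)\,[\eta(dy,dt)-N\lambda_t(y)\,dy\,dt]$, so it is a martingale starting from $1$.

The next inequality bounds the entropy of a part of the gas. Without the last term it would be an inequality of Shearer type. That term accounts for the exclusion across the boundary; for rods it is as large as the surface tension and cannot be discarded.

\begin{proposition}\label{prop:shearer}
Let $\xi$ have law proportional to $f\,d\nu$, with $f$ as in \eqref{stable}, and intensity $\lambda$. Let $U\subset\X$, and let $m'$ be the integrated intensity of $\xi\setminus U$ under its conditional law given $\xi\cap U$. Then
\[
S(\xi\cap U)\ge-E\int_0^1\!\!\int_U\phi(\lambda_t)\,dx\,dt+E\int_0^1\!\!\int_U\lambda_t\,T_Nm'_t\,dx\,dt .
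\]
\end{proposition}

\begin{proof}
The intensity of $\xi\cap U$ is $\lambda^U_t=E[\lambda_t\mid\xi_{t-}\cap U]$ on $U$, the conditioning including the arrival times. Therefore
\[
E\phi(\lambda_t)-E\phi(\lambda_t^U)=E\big[\lambda_t\log(\lambda_t/\lambda^U_t)\big].
\]
Let $Y'$ be the martingale \eqref{mart} of $\xi\setminus U$ under the conditional law. Where $\lambda_t>0$ we have $\log Y'_t=T_Nm'_t$, for almost every $t$. The inequality $a\log(a/a')\ge a-a'$, with $a'=\lambda^U_tY'_t$, gives
\[
\lambda_t\log(\lambda_t/\lambda^U_t)\ge\lambda_tT_Nm'_t+\lambda_t-\lambda^U_tY'_t .
\]
Since $E[Y'_t\mid\xi\cap U]=1$, the last two terms have the same expectation. Integrate and use \eqref{ent}.
\end{proof}

\subsection{A class of contour configurations}

Consider a three dimensional torus divided into $\ell^3$ cubic \emph{boxes}, $\ell\ge10$. Two boxes \emph{touch} if their closures meet, and connectedness refers to this relation. A \emph{pattern} is a labelling $\sigma$ of the boxes by $\{*,0,\dots,q\}$ in which touching boxes never carry two different numbers. We denote by $\Gamma$ the union of the boxes labelled $*$, by $n$ their number, and by $V_s$ the union of the boxes labelled $s$.

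Every pattern can be approximated by one from a family whose size does not depend on the volume.

\begin{lemma}\label{lem:count}
For every $b>0$ there are a constant $C=C(b,q)$ and a family $\mathcal P$ of patterns, with at most $C^n$ members for each value $n\ge1$, such that the following holds. For every pattern $\sigma'$ there is $\sigma\in\mathcal P$, with sets $\Gamma,V_0,\dots,V_q$, such that
\begin{itemize}
\item[i)] $\sigma'=\sigma$ on $\Gamma$ and on the boxes touching $\Gamma$;
\item[ii)] for each $s$, $\sigma'=s$ on at least a fraction $1-b$ of $V_s$.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{contour} is a connected component of $\{\sigma'=*\}$, recorded together with the labels of the boxes touching it. There are at most $C_0^k$ possible contours of $k$ boxes through a given box, and a pattern with $n\ge1$ is determined by its contours.

Call a contour \emph{local} if it fits in a cube of side at most $\ell/2$. Its \emph{hull} is then the complement of the largest component of its complement. A local contour of $k$ boxes has a hull of at most $k^3$ boxes. Two hulls are nested or disjoint, and every contour inside a hull is local. The boxes outside a hull that touch it form a connected set \cite{Ti}, so they carry a single label, the \emph{outer label}.

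We declare contours \emph{active} step by step, starting with the non-local ones. Call a contour \emph{exposed} if it is inactive and is not in the hull of another inactive contour. The current pattern is obtained from $\sigma'$ by giving to the whole hull of each exposed contour its outer label. Only exposed contours will be activated. Hence an active contour and the boxes touching it are never relabelled, and i) holds at all times.

Fix $\kappa>0$ with $\sum_kk^3\kappa^k\le b$, and let $v_s$ be the number of boxes labelled $s$ in the current pattern. If, for some $s$ and $k$, the number $j$ of exposed contours with $k$ boxes and outer label $s$ exceeds $\kappa^kv_s$, activate these $j$ contours. Repeat as long as possible. At the end the relabelled hulls fill at most a fraction $b$ of each $V_s$, which is ii).

Let $\mathcal P$ be the set of all possible outcomes. Given the current pattern and $s,k,j$, a step can be made in at most
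\[
\binom{v_s}{j}C_0^{kj}\le(e\kappa^{-k})^jC_0^{kj}
\]
ways. So a step adding $n'=kj$ boxes can be made in at most $C_1^{n'}$ ways. A non-local contour has $k\ge\ell/2$ boxes, so it too can be chosen in at most $\ell^3C_0^k\le C_1^k$ ways. If there are no non-local contours, there are $q+1$ initial patterns. Summing over the compositions of $n$ gives at most $(q+1)(2C_1)^n$ outcomes.
\end{proof}

\section{Long hard rods in the continuum}

\subsection{The model and its phase transition}

Let $\Sp$ be the unit sphere of $\R^3$ with $\omega$ and $-\omega$ identified, and let $d\omega$ be its uniform probability. A rod is a pair $x=(r,\omega)\in\R^3\times\Sp$, with axis $r+[-\frac12,\frac12]\omega$, and $dx=dr\,d\omega$. Two rods overlap if their axes are at distance less than $1/(2N)$. Thus the rods are spherocylinders whose ratio of length to diameter is $2N$.

We take $\X=\Lambda\times\Sp$, where $\Lambda$ is a bounded Borel set or the torus $\T=(\R/L\mathbb Z)^3$. A rod is said to lie in a region if its center does. The pressure $P(z)=\lim|\Lambda|^{-1}\log Z$ exists along cubes and along tori, with the same value, and is convex in $\log z$ \cite{Ru1}. Gibbs measures on $\R^3$ are defined by the usual DLR equations.

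Onsager's functional acts on functions $a:\Sp\to[0,\infty)$:
\[
F_\zeta(a):=\int\phi(a)\,d\omega+\frac12\langle a,Ka\rangle,\qquad Ka(\omega):=\int|\omega\times\omega'|\,a(\omega')\,d\omega' .
\]

\begin{proposition}\label{prop:mf}
There are $\zeta_c>0$ and $0<\rho_-<\rho_+$ such that the set $\cM$ of minimizers of $F_{\zeta_c}$ has the following properties.
\begin{enumerate}
\item Its elements solve $a=\zeta_ce^{-Ka}$. They are uniformly Lipschitz, with values in $[\zeta_ce^{-\zeta_c},\zeta_c]$.
\item $\cM$ is a disjoint union of compact sets $\cM_0,\dots,\cM_q\subset C(\Sp)$, with $1\le q<\infty$. Any two points of $\cM_s$ are joined by a rectifiable curve in $\cM_s$.
\item $\cM_0$ consists of the constant function $\rho_-$. The other minimizers are not constant, and the least of their masses $\int a\,d\omega$ is $\rho_+$.
\end{enumerate}
\end{proposition}

The proof is in the Appendix. One expects that $q=1$ and that $\cM_1$ is a single orbit of the rotation group, but we do not need this. Numerically, $\frac\pi8\rho_-\approx3.29$ and $\frac\pi8\rho_+\approx4.19$ \cite{VL}.

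A \emph{site} is a unit cube of the integer grid. For a site $i$, let
\[
\hat\eta_i:=\frac1N\sum_{(r,\omega)\in\eta,\ r\in i}\delta_\omega
\]
record the directions of the rods in $i$. For measures on $\Sp$, the symbols $\|\cdot\|$ and $\dist$ refer to the norm dual to the $1$-Lipschitz functions bounded by $1$. We identify $a$ with $a\,d\omega$.

\begin{theorem}\label{th:main}
Let $0<\e<(\rho_+-\rho_-)/3$. There are $N_0$, an integer $M$ and $c>0$ such that for every $N\ge N_0$ there is an activity $z_c$, with $|z_c/N-\zeta_c|\le\e$, for which the following hold.
\begin{enumerate}
\item The pressure is not differentiable at $z_c$:
\[
z_cP'(z_c-)\le(\rho_-+\e)N,\qquad z_cP'(z_c+)\ge(\rho_+-\e)N .
\]
\item At activity $z_c$ there are translation invariant Gibbs measures $\mu_-$ and $\mu_+$ with these two densities, and for every site $i$
\[
\mu_-\big(\dist(\hat\eta_i,\cM_0)\le\e\big)\ge1-\e,\qquad
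\mu_+\big(\dist(\hat\eta_i,\cM\setminus\cM_0)\le\e\big)\ge1-\e .
\]
\item There are activities $z_L\to z_c$ at which the Glauber dynamics on $\T$ satisfies $\alpha\le2\gamma\le e^{-cNL^2}$, for all large multiples $L$ of $M$.
\item For every $z>z_c$, the infima of $\alpha$ and $\gamma$ over bounded Borel sets $\Lambda$ are zero.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. We work on $\T$, with $L$ an integer. We fix $B:=3\zeta_c$ and assume $\zeta_c/2\le\zeta\le B/e$. A \emph{profile} is a measurable function $\rho:\X\to[0,B]$. A function is called \emph{bounded} if it has a deterministic bound independent of $N$ and $L$. The symbol $o(1)$ refers to $N\to\infty$. It is uniform in $L$, $\zeta$, $t$, in all the sets involved, and in all functions with a given bound.

\subsection{The Onsager functional as a limit}

For a function $\rho$ on $\X$ define
\[
\bar\rho(r,\omega):=\int_{-1/2}^{1/2}\rho(r+t\omega,\omega)\,dt,\qquad T\rho:=\overline{K\bar\rho},\qquad
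\cH(\rho):=\int\phi(\rho)\,dx+\frac12\langle\rho,T\rho\rangle ,
\]
where $K$ acts on the variable $\omega$. Let $k:=\lceil\log N\rceil$. Divide each site into $k^3$ equal cubes, and $\Sp$ into $O(k^2)$ sets of positive measure and diameter at most $1/k$. The products are called \emph{cells}. We denote by $\Pi$ the operator that replaces a function, or a measure, by its average density on each cell.

\begin{lemma}\label{lem:op}
The operators $T_N-T$, $T-\Pi T$ and $T-T\Pi$ have norm $o(1)$ on $L^2(\X)$.
\end{lemma}

\begin{proof}
This is an instance of velocity averaging \cite{GLPS}. Take Fourier series in $r$ and put $j(t):=\sin(t/2)/(t/2)$. At frequency $p$, the operator $T$ acts on $L^2(\Sp)$ with kernel
\[
j(p\cdot\omega)\,|\omega\times\omega'|\,j(p\cdot\omega').
\]
Its Hilbert--Schmidt norm is at most $\int j(p\cdot\omega)^2d\omega\le C/|p|$.

Rods $(r,\omega)$ and $(r',\omega')$ overlap when $r'-r$ is within distance $1/(2N)$ of the centered rhombus with sides $\omega,\omega'$. This set is a prism of thickness $1/N$, together with a set of volume $O(N^{-2})$. Up to $O(1/N)$, the kernel of $T_N$ is therefore that of $T$ multiplied by $j(p\cdot\mathbf n/N)$, where $\mathbf n$ is a unit normal to the rhombus. Treating $|p|\le\sqrt N$ and $|p|>\sqrt N$ separately gives the first claim.

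The frequencies $|p|>\sqrt k$ contribute $O(k^{-1/2})$ to $T$. At the other frequencies the kernel is $O(\sqrt k)$-Lipschitz in $\omega$, so averaging in $\omega$ over the cells changes it by $O(k^{-1/2})$. The same bound holds for averaging in $r$, by the Poincar\'e inequality on cubes. This proves the second claim, and the third is its adjoint.
\end{proof}

For a random function $f$ on $\X$ put $[f]:=\sup_iE\|f\|_{L^1(i\times\Sp)}$, and write $f\simeq g$ if $[f-g]=o(1)$. The operators $T_N$ and $T$ are positivity preserving and symmetric, have range at most $2$, and satisfy $T_N1,T1\le2$ for large $N$. So Lemma \ref{lem:op} gives the following rules for bounded $f,g,u$. We always have $Tg\simeq\Pi Tg$, and
\begin{equation}\label{rules}
\Pi f\simeq\Pi g\quad\Longrightarrow\quad
\begin{cases}T_Nf\simeq Tf\simeq Tg,\\ \Pi(fu)\simeq\Pi(gu)\quad\text{whenever }u\simeq\Pi u.\end{cases}
\end{equation}
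In particular $\Pi f\simeq\Pi g$ implies $\Pi(fT_Nf)\simeq\Pi(fTf)\simeq\Pi(gTg)$.

\begin{lemma}\label{lem:lln}
If $\eta$ has bounded intensity in some filtration, and $g$ is bounded and deterministic, then $\Pi\eta_t/N\simeq\Pi m_t$ and $\Pi(gY_t)\simeq\Pi g$.
\end{lemma}

\begin{proof}
The integrals of $\eta_t/N-m_t$ and of $g(Y_t-1)$ over a cell are martingales starting from $0$. They are compensated sums of jumps of size at most $C/N$, occurring at rate at most $CN$. So their variances are $O(1/N)$. There are only $O(k^5)$ cells per site.
\end{proof}

Let $D$ be a union of sites. A \emph{tilt} is a function $G(\eta)=\sum_{i\subset D}g_i(\hat\eta_i)$ with $1$-Lipschitz $g_i$. We define $G(\rho)$ in the same way, from $\hat\rho_i:=\int_i\rho(r,\cdot)\,dr$. If $\rho$ is bounded and $\Pi\eta/N\simeq\Pi\rho$, then $E\|\hat\eta_i-\hat\rho_i\|=o(1)$.

In the next statement the set $O$ is arbitrary, so it can encode any boundary condition.

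\begin{proposition}\label{prop:ons}
Let $O\subset D\times\Sp$ be measurable, let $G$ be a tilt, and put $f(\eta):=\ind(\eta\subset O)I(\eta)e^{NG(\eta)}$.
\begin{enumerate}
\item For every bounded $\rho\ge0$ vanishing outside $O$,
\[
\frac1N\log\int f\,d\nu\ge G(\rho)-\cH(\rho)-o(1)|D| .
\]
\item Let $\eta$ have law proportional to $f\,d\nu$. Then $\rho:=\ind_O\,\Pi m_1/\Pi\ind_O$, with $0/0:=0$, is a random profile with $\Pi\rho\simeq\Pi\eta/N$, and
\[
\frac1N\log\int f\,d\nu\le E\big[G(\rho)-\cH(\rho)\big]+o(1)|D| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\eta$ be the process with intensity
\[
\lambda_t(x)=\rho(x)e^{tT\rho(x)}\prod_{y\in\eta_{t-}}\big(1-h(x,y)\big).
\]
It lies in $O$ and has no overlaps. With $v_t:=T_Nm_t-tT\rho$ we have $\lambda_t=\rho Y_{t-}e^{-v_t}$. Lemmas \ref{lem:lln} and \ref{lem:op} give, respectively,
\[
[\Pi(\lambda_t-\rho)]\le o(1)+C[v_t],\qquad [v_t]\le o(1)+C\int_0^t[\Pi(\lambda_{t'}-\rho)]\,dt' .
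\]
By Gronwall's lemma $v_t\simeq0$, and then $\Pi\eta/N\simeq\Pi\rho$. Since $EY_t=1$ and $\rho\log\rho$ is bounded, \eqref{ent} yields
\[
-S(\eta)=E\int_0^1\!\!\int Y_te^{-v_t}\big(\phi(\rho)+t\rho\,T\rho\big)\,dx\,dt=\cH(\rho)+o(1)|D| .
\]
Now apply \eqref{gibbs}.

(2) Condition \eqref{stable} holds and $\lambda_t\le B\ind_O$, so $\rho\le B$. Also $\Pi\rho=\Pi m_1\simeq\Pi\eta/N$. The inequality $a\log(a/a')\ge a-a'$, with $a=\lambda_t$ and $a'=\rho Y_t$, gives almost everywhere
\[
-\phi(\lambda_t)\le\rho Y_t-\lambda_t\log(\rho/\zeta)-\lambda_tT_Nm_t .
\]
We integrate the three terms in $x$ and $t$, noting that $\rho$ is constant on the part of each cell lying in $O$. By Lemma \ref{lem:lln} with $g=\ind_O$, the first gives $\int\rho$, up to an error of mean $o(1)|D|$. The second gives exactly $-\int\rho\log(\rho/\zeta)$. The third gives $-\frac12\langle m_1,T_Nm_1\rangle$, which by \eqref{rules} is $-\frac12\langle\rho,T\rho\rangle$ up to an error of mean $o(1)|D|$. Hence $S(\eta)\le-E\cH(\rho)+o(1)|D|$. We conclude by the case of equality in \eqref{gibbs}.
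\end{proof}

The interaction is local in $\bar\rho$, since $\langle\rho,T\rho\rangle=\int\langle\bar\rho(r,\cdot),K\bar\rho(r,\cdot)\rangle\,dr$. So by Jensen's inequality $\cH(\rho)\ge\int F_\zeta(\bar\rho(r,\cdot))\,dr$, with equality if $\rho$ does not depend on $r$. Proposition \ref{prop:ons} then gives
\begin{equation}\label{pressure}
p:=\frac{\log Z}{NL^3}=-\min F_\zeta+o(1).
\end{equation}

\subsection{Profiles of small free energy}

In this subsection $\phi$ and $\cH$ are taken at $\zeta_c$, and everything is deterministic. Put $p_c:=-\min F_{\zeta_c}$ and
\begin{equation}\label{dens}
e_\rho(r):=\int\Big(\overline{\phi(\rho)}-\phi(\bar\rho)\Big)(r,\omega)\,d\omega+\Big(F_{\zeta_c}\big(\bar\rho(r,\cdot)\big)+p_c\Big).
\end{equation}
Both summands are nonnegative. The function $e_\rho$ is bounded, and $e_\rho(r)$ depends only on $\rho$ within distance $1/2$ of $r$. It vanishes if $\rho$ is equal there to a fixed element of $\cM$. Moreover
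\[
\cF(\rho):=\int_\T e_\rho\,dr=\cH(\rho)+p_cL^3 .
\]
A cube $Q$ made of sites is \emph{$s$-regular with precision $\delta'$} if there is $a\in\cM_s$ such that $\|\rho-a\|_{L^1(i\times\Sp)}\le\delta'$ for every site $i\subset Q$.

\begin{lemma}\label{lem:rigid}
For every integer $W$ and every $\delta'>0$ there is $R$ with the following property. If $Q$ has side $W$, and the integral of $e_\rho$ over the $R$-neighborhood of $Q$ is at most $1/R$, then $Q$ is $s$-regular with precision $\delta'$ for some $s$.
\end{lemma}

\begin{proof}
Extend profiles periodically to $\R^3$. It suffices to consider profiles $\rho_n$ with $e_{\rho_n}\to0$ in $L^1_{\rm loc}$, and to show that a subsequence approaches $\cM$ in $L^1(Q\times\Sp)$. All limits below are in $L^1_{\rm loc}$.

Since $\phi''\ge1/B$, the first summand of \eqref{dens} controls the variance of $\rho_n(r+t\omega,\omega)$ over $|t|\le1/2$. So along a subsequence
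\[
\rho_n(r+t\omega,\omega)-\rho_n(r,\omega)\to0
\]
for almost every $|t|<1$. The set of such $t$ is closed under addition, so it is all of $\R$. In particular $\rho_n-\bar\rho_n\to0$.

A minimizing sequence for $F_{\zeta_c}$ with values in $[0,B]$ approaches $\cM$ in $L^1$, because $K$ is compact and $\phi$ is uniformly convex. By the second summand of \eqref{dens}, there are therefore measurable maps $r\mapsto a_n(r,\cdot)\in\cM$ with $\rho_n-a_n\to0$. Writing $\omega(y)$ for the direction of $y\in\R^3$, we get
\[
a_n\big(r+y,\omega(y)\big)-a_n\big(r,\omega(y)\big)\to0\quad\text{in }L^1_{\rm loc}(dr\,dy).
\]
Fix $v\in\R^3$ and use this at $(r,y)$ and at $(r+v,y-v)$, which have the same endpoint $r+y$. The elements of $\cM$ are uniformly Lipschitz, and $\omega(y-v)$ is within $C|v|/|y|$ of $\omega(y)$. Averaging over $A\le|y|\le2A$ we find
\[
\limsup_n\int_Q\int|a_n(r+v,\omega)-a_n(r,\omega)|\,d\omega\,dr\le C|Q|\,|v|/A .
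\]
As $A$ is arbitrary, the limit is zero. Integrating in $v$ gives $\int_Q\int_Q\|a_n(r,\cdot)-a_n(r',\cdot)\|_{L^1}\,dr\,dr'\to0$. So $\rho_n$ is close on $Q$ to $a_n(r'_n,\cdot)\in\cM$, for suitable $r'_n$.
\end{proof}

Fix $a_s\in\cM_s$ for each $s$. We now choose three constants, in this order: a small $\delta>0$, such that distinct sets $\cM_s$ are at distance more than $4\delta$; a small $b>0$; and a large integer $M$. In this subsection and the next, $C$ denotes constants independent of $\delta,b,M,N,L$.

The next lemma deals with the continuous degeneracy. It says that a profile which is locally close to $\cM_s$ can be turned into $a_s$ at a small cost per unit area. A \emph{tile} is a cube of the grid of side $W$, and we assume that $W$ divides $L$.

\begin{lemma}\label{lem:interp}
Given $\delta$ and $b$, there are $\delta'\le\delta$ and integers $w,W$ with the following property. For every profile $\rho$, every $s$ and every $1$-Lipschitz $d:\T\to\R$ there are profiles $\rho^l$, $l\in\R$, equal to $\rho$ on $\{d\ge l\}$ and to $a_s$ on $\{d\le l-w\}$, such that for each tile $Q$
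\[
\int_\R dl\int_{Q\cap\{d<l+1\}}e_{\rho^l}\,dr\le
\begin{cases}b|Q|&\text{if $Q$ is $s$-regular with precision $\delta'$},\\ C|Q|&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
Take a finite $\delta'$-net of $\cM_s$, and join each of its points to $a_s$ by a curve in $\cM_s$. The lengths are bounded by some $A=A(\delta')$. On a tile that is not $s$-regular, set $\rho^l=a_s$ on $\{d<l\}$. On an $s$-regular tile, $\rho$ is within $2\delta'$ on every site of a point $a$ of the net. Parametrize its curve as $a(t)$, $0\le t\le w$, at constant speed, and extend it by constants to $\R$. Set $\rho^l(r,\cdot)=a(l-d(r))$ on $\{d<l\}$.

A point $r$ contributes only for $d(r)-1<l<d(r)+w+1$. So the points within distance $1$ of $\partial Q$ contribute at most $C(w/W)|Q|$. If $Q$ is not $s$-regular, each other point contributes only for $|l-d(r)|<1$, which gives $C|Q|$.

Let $Q$ be $s$-regular, and consider the points away from $\partial Q$. For the profile $a(l-d(\cdot))$, expand \eqref{dens} at $r$ around the minimizer $a(l-d(r))$. The linear term vanishes, and minimizers are bounded away from zero, so the density is at most $C(A/w)^2$. This profile agrees with $\rho^l$ near $r$ when $l\ge d(r)+1$. For $|l-d(r)|<1$ we use the bound
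\[
|e_{\rho'}(r)-e_{\rho''}(r)|\le C\int\overline{|\rho'-\rho''|^{1/2}}(r,\omega)\,d\omega,
\]
valid for any two profiles. The total is at most $C(\sqrt{\delta'}+A^2/w+w/W)|Q|$. Choose $\delta'$, then $w$, then $W$.
\end{proof}

A measure on $\Sp$ has \emph{type} $s$ if it is within distance $2\delta$ of $\cM_s$, and type $*$ if there is no such $s$. The type of a site $i$ in a configuration $\eta$ is the type of $\hat\eta_i$.

Let $M$ be a multiple of $W$, let $L\ge10M$ be a multiple of $M$, and divide $\T$ into boxes of side $M$. For a box $Q$, let $3Q$ be the union of $Q$ and the boxes touching it. Given the types of the sites, $Q$ receives the \emph{label} $s$ if all but at most $bM^3$ sites of $3Q$ have type $s$, and the label $*$ if there is no such $s$. These labels form a pattern.

For a pattern $\sigma$ with $n\ge1$ we define, using the sup-distance on $\T$,
\[
d:=\dist(\cdot,\Gamma),\qquad d_s:=\dist(\cdot,V_s^c),\qquad D:=\{d\le2M\},\qquad A_s:=V_s\setminus D .
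\]
Then $d_s=d$ on $V_s$, and $|D|\le125M^3n$. An assignment $\theta$ of types to the sites of $D$ is \emph{compatible} with $\sigma$ if it gives the labels prescribed by $\sigma$ to the boxes in $\Gamma$ or touching $\Gamma$. Given $\theta$ and a profile $\rho$, a site $i\subset D$ is \emph{misread} if $\dist(\hat\rho_i,\cM_s)\le\delta$ for some $s\ne\theta_i$. Let $\mathsf m$ be the number of misread sites.

\begin{lemma}\label{lem:cut}
There is $c_0=c_0(\delta)>0$ such that the following holds if $b$ is small enough and then $M$ is large enough. Let $\theta$ be compatible with $\sigma$, and let $\rho$ be a profile. Then there are profiles $\rho_0,\dots,\rho_q$, with $\rho_s=a_s$ on $\{d_s\le M\}$ and $\rho_s=\rho$ on $\{d_s\ge5M/3\}$, such that
\[
\sum_s\cF(\rho_s)\le\cF(\rho)+\delta\,\mathsf m-c_0b^{2/3}M^2n .
\]
\end{lemma}

\begin{proof}
Put $J(l):=\int_{\{d<l\}}e_\rho$. We first bound from below the free energy carried by $\Gamma$. Call two sites with a common face a \emph{broken pair} unless they have the same numerical type in $\theta$. Let $Q\subset\Gamma$ be a box. In $3Q$, the sites of any given numerical type have a complement of size more than $bM^3$. So after deleting the broken pairs from the grid, some union of connected components has size between $bM^3$ and $(27-b)M^3$. By the edge isoperimetric inequality in a cube, $3Q$ contains at least $(bM^3)^{2/3}/C$ broken pairs.

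Apply Lemma \ref{lem:rigid} with side $2$ and precision $\delta$, obtaining $R_0$. Each broken pair either contains a misread site, or has $\int e_\rho>1/R_0$ within distance $R_0+4$. Summing over $Q$, with bounded multiplicities, we get for some $c_0(\delta)>0$
\begin{equation}\label{peierls}
J(4M/3)+\delta\,\mathsf m\ge4c_0b^{2/3}M^2n .
\end{equation}

Now let $\rho^l_s$ be given by Lemma \ref{lem:interp} for $\rho$, $s$ and $d_s$, with $4M/3\le l\le5M/3$. For large $M$ these profiles have the required values, and
\[
\sum_s\cF(\rho_s^l)=\cF(\rho)-J(l+1)+J'(l),\qquad J'(l):=\sum_s\int_{\{d_s<l+1\}}e_{\rho^l_s}.
\]
Only tiles in $V_s\cap\{d\le5M/3+\sqrt M\}$ contribute to the term $s$ of $J'$. Among them, those that are not $s$-regular with precision $\delta'$ are of three kinds.
\begin{itemize}
\item Tiles that are $s'$-regular for some $s'\ne s$. Each of their sites is misread or has type different from $s$. Every site of $V_s\cap D$ lies in $3Q'$ for a box $Q'\subset V_s$ touching $\Gamma$. So by compatibility these tiles have volume at most $CbM^3n+\mathsf m$.
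\item Tiles meeting $\{d\ge5M/3-2\sqrt M\}$. Their volume is at most $CM^{5/2}n$.
\item The remaining tiles, which are not regular for any index. By Lemma \ref{lem:rigid} their volume is at most $C'J(5M/3-\sqrt M)$, with $C'=C'(\delta,b)$.
\end{itemize}
By Lemma \ref{lem:interp}, the average of $J'(l)$ over $l$ is therefore at most
\[
\frac CM\Big(bM^3n+\mathsf m+M^{5/2}n+C'J(5M/3-\sqrt M)\Big).
\]
The average of $J(l+1)$ is at least $3M^{-1/2}J(5M/3-\sqrt M)$. Hence for large $M$ there is $l$ with
\[
J'(l)\le\tfrac12\big(J(l+1)+\delta\,\mathsf m\big)+CbM^2n .
\]
Together with \eqref{peierls}, this proves the claim as soon as $Cb\le c_0b^{2/3}$.
\end{proof}

\subsection{The Peierls estimate}

For a pattern $\sigma$, let $\mathcal A_\sigma$ be the event that the types of $\eta$ are compatible with $\sigma$ and that, for each $s$, at least $(1-2b)|V_s|$ sites of $V_s$ have type $s$.

\begin{proposition}\label{prop:key}
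Given $\delta$, let $b$ be small enough and then $M$ large enough. There are $\tau,\e_0>0$ and $N_0$ such that, for $N\ge N_0$, $|\zeta-\zeta_c|\le\e_0$, every multiple $L\ge10M$ of $M$ and every pattern with $n\ge1$,
\[
\mu(\mathcal A_\sigma)\le e^{-\tau Nn}.
\]
\end{proposition}

\begin{proof}
Here $o(1)$ refers to the joint limit $N\to\infty$, $\zeta\to\zeta_c$, with $\delta,b,M$ fixed. Thus $o(1)|D|=o(1)n$, and Proposition \ref{prop:ons} holds with $\cH$ taken at $\zeta_c$.

\smallskip\noindent\emph{Step 1: a reference state for each phase.}
Let $\chi_s$ be a $(1/\delta)$-Lipschitz function with values in $[0,1]$, equal to $1$ on measures of type $s$ and to $0$ at distance at least $3\delta$ from $\cM_s$. For $0\le\beta\le\delta$ put
\[
p_s(\beta):=\frac1{NL^3}\log\int I(\eta)\exp\Big(N\beta\sum_i\chi_s(\hat\eta_i)\Big)d\nu .
\]
This function is convex, and $p_s(0)=p=p_c+o(1)$ by \eqref{pressure}. Proposition \ref{prop:ons}(1) with $\rho=a_s$ gives $p_s(\beta)\ge p_c+\beta-o(1)$. Therefore
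\[
\beta_s:=\min\{\beta\ge0:\ p_s'(\beta)\ge1-2b\}
\]
exists and is $o(1)$. Writing $p_s:=p_s(\beta_s)$, we have, with no error term,
\begin{equation}\label{ps}
p_s\le p+(1-2b)\beta_s .
\end{equation}

Put $G_s^A:=\beta_s\sum_{i\subset A}\chi_s(\hat\eta_i)$. Let $\xi$ have law proportional to $Ie^{NG^\T_s}d\nu$, and let $u:=\Pi m_1$ be its random profile. Their laws are invariant under integer translations. Since $p_s\ge p_c-o(1)$, Proposition \ref{prop:ons}(2) gives
\begin{equation}\label{small}
E\int_ie_u\,dr=o(1)\quad\text{for every site }i.
\end{equation}
By Lemma \ref{lem:rigid}, a given tile is $s'$-regular for some $s'$ with probability $1-o(1)$. If $s'\ne s$, then $\chi_s(\hat u_i)=0$ on that tile. But $E\chi_s(\hat u_i)=p_s'(\beta_s)+o(1)$. So each tile is $s$-regular for $u$ with probability at least $1-2b-o(1)$.

\smallskip\noindent\emph{Step 2: cutting.}
For a configuration $\eta$ in $A_s$, let $\Psi_s(\eta)$ be the infimum of $\cF(\rho)$ over the profiles that equal $a_s$ on $\{d_s\le M\}$, vanish on $A_s$, and vanish on the rods overlapping $\eta$. It is finite, and continuous in the rods of $\eta$. Define
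\[
X_s:=\int_{\eta\subset A_s\times\Sp}I(\eta)\exp\big(NG_s^{A_s}(\eta)-N\Psi_s(\eta)\big)\,d\nu .
\]
Fix a compatible $\theta$ and the configuration $\eta$ outside $D$. Let $O$ be the set of rods in $D$ that do not overlap $\eta$. Consider the tilt $G$ in which $-g_i$ is the distance from the set of measures of type $\theta_i$. It vanishes on configurations with types $\theta$, and $G(\rho)\le-\delta\,\mathsf m$ for every profile.

If $\rho$ vanishes outside $O$, the profiles $\rho_s$ of Lemma \ref{lem:cut} are allowed in the definition of $\Psi_s$. So by Proposition \ref{prop:ons}(2), the $\nu$-measure of the admissible configurations in $D$ with types $\theta$ is at most
\[
\exp N\Big(p_cL^3-\sum_s\Psi_s(\eta\cap A_s)-c_0b^{2/3}M^2n+o(1)n\Big).
\]
There are at most $(q+2)^{|D|}=e^{o(1)Nn}$ choices of $\theta$. Moreover, on $\mathcal A_\sigma$ we have $G_s^{A_s}\ge(1-2b)\beta_s|V_s|-o(1)n$. Integrating over $\eta$, we obtain
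\begin{multline}\label{cut}
\frac1N\log\big(Z\mu(\mathcal A_\sigma)\big)\le p_cL^3-c_0b^{2/3}M^2n+o(1)n\\
+\sum_s\Big(\frac1N\log X_s-(1-2b)\beta_s|V_s|\Big).
\end{multline}

\smallskip\noindent\emph{Step 3: filling.}
We claim that
\begin{equation}\label{fill}
\frac1N\log X_s\le(p_s-p_c)|V_s|+CbM^2n+o(1)n .
\end{equation}
Write $V:=V_s$ and $U:=V^c$, and let subscripts $U,V$ denote restrictions. Fix $\eta$ in $A_s$ and a profile $\rho$ allowed in the definition of $\Psi_s(\eta)$. Let $\mathcal Z(\xi_U,\eta)$ be the partition function of the rods in $D\cap V$ that overlap neither $\xi_U$ nor $\eta$. Since $\beta_s\ge0$, and rods in $U$ cannot overlap rods in $A_s$,
\begin{equation}\label{split}
e^{Np_sL^3}\ge\int_{\eta\subset A_s\times\Sp}I(\eta)\,e^{NG_s^{A_s}(\eta)+N\Theta(\eta)}\,d\nu,
\end{equation}
where
\[
\Theta(\eta):=S(\xi_U)+EG_s^U(\xi)+\frac1NE\log\mathcal Z(\xi_U,\eta).
\]
Here we have bounded the integral over the rods in $U$ by \eqref{gibbs}, using the reference state $\xi$ of Step 1. We estimate the terms of $\Theta$ in turn.

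\emph{The entropy in $U$.} Apply Proposition \ref{prop:shearer}. By translation invariance, its first term together with $EG^U_s$ is exactly $p_s|U|$. The second term involves only sites within distance $2$ of $V$. The arrival times in $\xi$ are independent and uniform, so $\Pi\xi_t/N\simeq t\,\Pi\xi/N$. By Lemma \ref{lem:lln}, it follows that $\Pi m_t\simeq tu$ and $\Pi m_t'\simeq tu_V$. Hence $T_Nm'_t\simeq t\,Tu_V$, and
\[
\Pi\int_0^1t\lambda_t\,dt=\Pi\Big(m_1-\int_0^1m_t\,dt\Big)\simeq\frac u2 .
\]
By \eqref{rules},
\begin{equation}\label{f1}
S(\xi_U)+EG_s^U(\xi)\ge p_s|U|+\tfrac12E\langle u_U,Tu_V\rangle-o(1)n .
\end{equation}

\emph{A profile joining $u$ to $\rho$.} Apply Lemma \ref{lem:interp} to $u$, $s$ and the function $-d_s$, and average over $l\in[-2M/3,-M/3]$. By \eqref{small} and the bound on the probability that a tile is $s$-regular, there is such an $l$ with
\begin{equation}\label{f2}
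E\int_Ve_{u^l}\,dr\le CbM^2n+o(1)n .
\end{equation}
Let $v$ be equal to $u^l$ on $\{d_s\le M\}$ and to $\rho$ elsewhere. Both $u^l$ and $\rho$ equal $a_s$ on $\{2M/3+w\le d_s\le M\}$, so $e_v=e_{u^l}+e_\rho$. Also $v=u$ on $\{d_s\le M/3\}$.

\emph{The partition function of the layer.} Let $Y$ be the value at time $1$ of the martingale \eqref{mart} of $\xi_U$, in the filtration of $\xi$. The bounded function $\tilde v:=v_VY$ is supported in $D\cap V$, and vanishes on the rods overlapping $\xi_U$ or $\eta$. So for every realization of $\xi$, Proposition \ref{prop:ons}(1) gives $\frac1N\log\mathcal Z\ge-\cH(\tilde v)-o(1)n$.

We have $Y=1$ on $\{d_s>2\}$. On the other sites $v_V$ is constant on cells, and $\Pi Y\simeq1$ by Lemma \ref{lem:lln}. Thus $\Pi\tilde v\simeq\Pi v_V$. Moreover
\[
\phi(\tilde v)=Y\big(\phi(v_V)+v_VT_N(\ind_Um_1)\big),\qquad T_N(\ind_Um_1)\simeq Tu_U .
\]
By \eqref{rules},
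\begin{equation}\label{f3}
\frac1NE\log\mathcal Z\ge-E\big[\cH(v_V)+\langle v_V,Tu_U\rangle\big]-o(1)n .
\end{equation}

\emph{Cancellation of the boundary terms.} Since $v=u_U+v_V$,
\[
\tfrac12\langle u_U,Tu_V\rangle-\cH(v_V)-\langle v_V,Tu_U\rangle=\int_{U\times\Sp}\big(\phi(u)+\tfrac12uTu\big)dx-\cH(v).
\]
By translation invariance, the integral on the right has expectation $|U|L^{-3}E\cH(u)=E\int_U(e_u-p_c)$. As $e_v=e_u$ on $U$, the whole right side has expectation $-E\int_V(e_v-p_c)$. Adding \eqref{f1} and \eqref{f3}, and using \eqref{f2}, we get
\[
\Theta(\eta)\ge p_s|U|+p_c|V|-\cF(\rho)-CbM^2n-o(1)n .
\]
The errors are uniform in $\rho$ and $\eta$. Optimizing over $\rho$ and inserting the result in \eqref{split} proves \eqref{fill}.

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{cut}, \eqref{fill} and \eqref{ps},
\[
\frac1N\log\big(Z\mu(\mathcal A_\sigma)\big)\le p_c|\Gamma|+p\sum_s|V_s|-\big(c_0b^{2/3}-Cb\big)M^2n+o(1)n .
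\]
The first two terms add up to $pL^3+o(1)n$, and $pL^3=\frac1N\log Z$. For small $b$ the claim follows with $\tau=c_0b^{2/3}M^2/2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Take $\delta$ and $b$ small compared with $\e$, and $M$, $\e_0\le\e$ as in Proposition \ref{prop:key}. Let $|\zeta-\zeta_c|\le\e_0$, and let $N$ and $L\in M\mathbb N$ be large. The letter $c$ denotes positive constants depending only on $\e$.

Apply Lemma \ref{lem:count} to the labels of a configuration, obtaining $\sigma\in\mathcal P$. A box with label $s$ has at least $(1-b)M^3$ sites of type $s$. So each $V_s$ has at least $(1-2b)|V_s|$ sites of type $s$, and if $n\ge1$ the configuration lies in $\mathcal A_\sigma$.

Suppose that no $V_s$ fills a fraction $1-b$ of the torus. Then either $\Gamma$ fills half of it, or the largest $V_s$ fills a fraction between $1/(2q+2)$ and $1-b$. The boxes outside $V_s$ that touch it lie in $\Gamma$, so in both cases $n\ge cL^2$ by the isoperimetric inequality. By Proposition \ref{prop:key}, this has probability at most $\sum_{n\ge cL^2}C(b,q)^ne^{-\tau Nn}$. Hence, outside an event of probability $e^{-cNL^2}$,
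\begin{equation}\label{dich}
\text{there is $s$ such that at least $(1-3b)L^3$ sites have type $s$.}
\end{equation}

The measure $\mu$ is stochastically dominated by the Poisson process of intensity $z$ \cite{GK}. If $n_i$ is the number of rods in the site $i$, it follows that $\mu[\exp\sum_i(n_i-BN)^+]\le2^{L^3}$. So $\sum_i(n_i-BN)^+\le bNL^3$ outside an event of probability $e^{-cNL^3}$.

Put $\varrho(\eta):=|\eta|/(NL^3)$. Outside these two events, $s=0$ in \eqref{dich} gives $\varrho\le\rho_-+2\delta+3bB+b$, while $s\ge1$ gives $\varrho\ge(1-3b)(\rho_+-2\delta)$. Therefore
\begin{equation}\label{bottle}
\mu\big(\rho_-+\e<\varrho<\rho_+-\e\big)\le e^{-cNL^2}.
\end{equation}

(1) If $P$ is differentiable at $z$, then $\varrho\to zP'(z)/N$ in probability as $L\to\infty$, by the exponential Chebyshev inequality. By \eqref{bottle}, the nondecreasing function $zP'(z)/N$ takes no value in $(\rho_-+\e,\rho_+-\e)$ for $|z/N-\zeta_c|\le\e_0$.

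On the other hand, testing $F_\zeta$ on $\cM$ gives $-\min F_\zeta\ge p_c+\rho_\pm\log(\zeta/\zeta_c)$ for both signs. By \eqref{pressure}, the average of $zP'(z)/N$ with respect to $\log z$ is then at most $\rho_-+o(1)$ over $\zeta\in[\zeta_c-\e_0,\zeta_c]$, and at least $\rho_+-o(1)$ over $\zeta\in[\zeta_c,\zeta_c+\e_0]$. So the function jumps across the forbidden interval at an interior point $z_c$.

(2) In a bounded region, all our measures have uniformly bounded densities with respect to a Poisson process. So along subsequences they converge on bounded local measurable functions. Let first $L\to\infty$, and then $z\uparrow z_c$ or $z\downarrow z_c$ through points of differentiability of $P$. The limits $\mu_\mp$ are translation invariant and satisfy the DLR equations at $z_c$. By Poisson domination their densities are $z_cP'(z_c\mp)$.

For $z<z_c$, the limit of $\varrho$ forces $s=0$ in \eqref{dich} with probability tending to one. For $z>z_c$ it forces $s\ge1$. By translation invariance a given site has the corresponding type with probability at least $1-3b$ in the limit. This proves (2).

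(3) Let $f$ be the indicator of $\{\varrho>(\rho_-+\rho_+)/2\}$. Its mean is continuous and increasing in $z$. As $L\to\infty$ it tends to $0$ for $z<z_c$ and to $1$ for $z>z_c$. So $\mu[f]=1/2$ at some $z_L\to z_c$, and there ${\rm Var}_\mu(f)=1/4$. A death changes $f$ only at one value of $|\eta|$, which lies in the event of \eqref{bottle}. Hence $\cE(f,f)\le\rho_+NL^3e^{-cNL^2}$, and (3) follows with a smaller $c$.

(4) Suppose that $\gamma\ge\gamma_0>0$ for all bounded Borel $\Lambda$, at some $z>z_c$. Taking $f=|\eta|$ gives ${\rm Var}_\mu|\eta|\le z|\Lambda|/\gamma_0$. Let $Q$ be a cube and $z'<z$, and choose $\Lambda_j\subset Q$ with $\ind_{\Lambda_j}\to z'/z$ weakly in $L^2(Q)$. Each term of the partition function converges. So the variance of $|\eta|$ converges to its value in $Q$ at activity $z'$, which is therefore at most $z|Q|/\gamma_0$. This bounds the second derivative of $|Q|^{-1}\log Z$ with respect to $\log z'$, uniformly in $Q$ and $z'<z$, and contradicts (1). \qed

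\begin{remark}
For rods, $z\int h(x,y)\,dy=\frac\pi4\zeta+O(1/N)$. So \eqref{dp} gives volume-independent entropy decay for $\zeta<4/\pi$ and large $N$, while Theorem \ref{th:main} excludes it for $\zeta>\zeta_c$. For this model the condition of \cite{DP} can be improved at most by a factor independent of the aspect ratio.
\end{remark}

\section{Appendix: Proof of Proposition \ref{prop:mf}}

Truncating $a$ at the level $\zeta$ decreases $F_\zeta$, so minimizers exist by weak compactness and lower semicontinuity. They are positive because $\phi'(0)=-\infty$, and they solve
\begin{equation}\label{el}
a=\zeta e^{-Ka}.
\end{equation}
The kernel of $K$ is Lipschitz with values in $[0,1]$. This gives (1), and shows that the solutions of \eqref{el} with $\zeta$ in a compact interval form a compact subset of $C(\Sp)$.

On spherical harmonics of even degree $l$, the operator $K$ has eigenvalue $\kappa_l=\frac12\int_{-1}^1\sqrt{1-t^2}\,P_l(t)\,dt$, where $P_l$ is the Legendre polynomial. In particular $\kappa_0=\pi/4$ and $\kappa_2=-\pi/32$. The function $1-\sqrt{1-t^2}$ is a power series in $t^2$ with positive coefficients, so $\kappa_l<0$ for all even $l\ge2$. The kernel vanishes on the diagonal, so $\sum_l(2l+1)\kappa_l=0$ by Mercer's theorem. Hence $|\kappa_l|\le\pi/96$ for $l\ge4$, and $\kappa_2$ is the lowest eigenvalue.

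The only constant solution of \eqref{el} is the number $\rho$ with $\rho e^{\pi\rho/4}=\zeta$. For $v\ge0$,
\[
\frac{F_\zeta(\rho v)-F_\zeta(\rho)}\rho=\int(v\log v-v+1)\,d\omega+\frac\rho2\langle v-1,K(v-1)\rangle .
\]
The values of $\rho$ for which the right side is nonnegative for all $v$ form a closed interval with endpoints $0$ and $\rho_-$. We have $\rho_->0$, because \eqref{el} is a contraction for small $\zeta$.

We show that $\rho_-<32/\pi$ by the classical argument based on the cubic term (see \cite{KR,CP}). For $\rho=32/\pi$ and $v=1+tP_2(\omega_3)$ the quadratic terms cancel. What remains is $-\frac{t^3}6\int P_2^3\,d\omega+O(t^4)$, and $\int P_2^3\,d\omega=2/35$. This is negative for small $t>0$.

Set $\zeta_c:=\rho_-e^{\pi\rho_-/4}$. The operator $1+\rho_-K$ is invertible. By the implicit function theorem, for $\zeta$ near $\zeta_c$ the constant is the only solution of \eqref{el} in a fixed neighborhood of $\rho_-$. For $\zeta>\zeta_c$ the minimizers are not constant, so they lie outside this neighborhood. As $\zeta\downarrow\zeta_c$ they accumulate at a point of $\cM$. Thus $\cM\setminus\{\rho_-\}$ is nonempty and compact.

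For a solution of \eqref{el} with mass $m$,
\[
-F_\zeta(a)=m+\tfrac12\langle a,Ka\rangle\le m+\tfrac\pi8m^2,
\]
with equality only if $a$ is constant. So every nonconstant element of $\cM$ has mass greater than $\rho_-$, and (3) follows by compactness.

Finally, $a\mapsto a-\zeta_ce^{-Ka}$ is real analytic on $C(\Sp)$, and its derivative is the identity plus a compact operator. By the Lyapunov--Schmidt reduction, its zero set near any $a\in\cM$ is the image, under an analytic embedding, of a real analytic subset of a finite dimensional ball. A compact semianalytic set has finitely many connected components, and any two points of a component are joined by a rectifiable curve in it \cite[Sections 2 and 6]{BM}. Hence every solution close enough to $a$ is joined to $a$ by a rectifiable curve of solutions. These are critical points of $F_{\zeta_c}$, so $F_{\zeta_c}$ is constant along the curve, and the curve lies in $\cM$. The classes of points joined by rectifiable curves in $\cM$ are therefore open in $\cM$. By compactness they are finite in number and compact, which proves (2). \qed

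\end{document}
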